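\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\ms}{\mathscr}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\begin{document}
\title{Tracial stability of graph products and chordal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a graph product of sufficiently large separable commutative $C^*$-algebras is tracially stable if and only if the graph is chordal. For any other graph, stability fails both for matrices, even flexibly, and for II$_1$-factors. The proof constructs locally rigid representations of graph products over cycles of length at least five. We give two applications. First, we determine the graphs for which the selective version of Lin's Theorem holds. Second, we show that a right-angled Artin group is Hilbert--Schmidt stable exactly when its graph is chordal, answering a question of Spaas.
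\end{abstract}

\maketitle

\section*{Introduction}

A system of relations is stable if its approximate solutions lie near exact ones. When errors are measured in a trace norm, this is formalized by the \emph{tracial stability} of Hadwin--Shulman \cite{hadshu}; see \S\S\ref{ts}. Atkinson \cite{atk} proved that graph products of commutative $C^*$-algebras are tracially stable over the graphs in his pincushion class, and asked whether the same is true over every finite graph. The square is a counterexample, by Ioana--Spaas \cite{ioaspa} for II$_1$-factors and by Ioana \cite{ioana} for matrices. In the positive direction, Spaas \cite{spaas} extended Atkinson's theorem to all chordal graphs; see also \cite{ffw} for a weaker form of stability. This left the graphs that are not chordal but have no induced square. In particular, the case of the right-angled Artin group of a cycle of length at least five is recorded as open in \cite[Remark 12]{spaas}.

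This article settles the remaining cases. Theorem \ref{main} shows that if the vertex algebras are commutative and large enough, then the graph product is stable if and only if the graph is chordal. The answer is the same for matrices, for II$_1$-factors, and for flexible stability. Corollary \ref{wild} determines the vertices at which noncommutative algebras may be allowed.

The proof has three parts. In Section \ref{exp} we construct many representations of one graph product of finite abelian groups over the $n$-cycle, in which any two nonadjacent vertex groups form a strong quantum expander. In \S\S\ref{rig} we show that every exact representation near a direct sum of these contains most of that sum. In \S\S\ref{obs} we use this rigidity to encode a system of real linear equations that is solvable up to small errors, although no assignment solves most of the equations exactly.

Several ideas come from earlier work. Rigidity was turned into instability by Becker--Lubotzky \cite{beclub} and Ioana--Spaas--Wiersma \cite{isw}, using forms of property (T); see also \cite{dogvig}. Quantum expanders were used for this purpose by Ioana \cite{ioana}. Our use of angles between fixed subspaces is in the spirit of \cite{dymjan,ershjai}. Lemma \ref{nosol} adapts the usual proof of relative property (T) for $\mb{Z}^2\rtimes \mathrm{SL}_2(\mb{Z})$ (cf.\ \cite{burger}).

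In Section \ref{sellin} we apply Theorem \ref{main} to find the exact range of Atkinson's selective version of Lin's Theorem. In Section \ref{groups} we classify the stable right-angled Artin groups and exhibit hyperbolic right-angled Coxeter groups that are not flexibly stable.

\section{Preliminaries}

\subsection{Tracial stability}\label{ts}
Fix a free ultrafilter $\mc{U}$ on $\mb{N}$. Sequences are indexed by $T$, which we often suppress, and limits in $T$ are taken along $\mc{U}$. All $C^*$-algebras and their representations are unital. We write $\tau$ for the trace of a finite factor and $\|x\|_2=\tau(x^*x)^{1/2}$.

\begin{dfn}[\cite{hadshu}]
Let $\ms{C}$ be a class of $C^*$-algebras. A $C^*$-algebra $\mc{A}$ is \emph{$\ms{C}$-tracially stable} if every $*$-homomorphism from $\mc{A}$ to a tracial ultraproduct $(M_T,\tau_T)^{\mc{U}}$, with $M_T\in\ms{C}$, is induced by $*$-homomorphisms $\mc{A}\to M_T$ defined for $\mc{U}$-almost all $T$.
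\end{dfn}

We write \textbf{matrix} and \textbf{II}$_1$ for the classes of matrix algebras and II$_1$-factors. A class is \emph{admissible} if it consists of real rank zero algebras and is closed under isomorphisms, direct sums and unital corners. The finite von Neumann algebras form an admissible class.

An \emph{enlargement} of a sequence of matrix algebras $M_T$ is a sequence of matrix algebras $\widehat M_T$ with $M_T=e_T\widehat M_Te_T$ for projections $e_T$ satisfying $\tau(e_T)\to1$. The two sequences have the same ultraproduct. We call $\mc{A}$ \emph{flexibly stable} if every $*$-homomorphism into an ultraproduct of matrix algebras lifts to some enlargement (cf.\ \cite{beclub}). By convention, the only enlargement of a sequence of II$_1$-factors is the sequence itself.

\subsection{Graph products}\label{gp}
Graphs are finite and simplicial. The graph product $\bigstar_\Gamma\mc{A}_v$ is the universal $C^*$-algebra generated by the $\mc{A}_v$, $v\in V\Gamma$, with $\mc{A}_v$ and $\mc{A}_w$ commuting whenever $v,w$ are adjacent. We then say that the $\mc{A}_v$ \emph{commute according to $\Gamma$}. Graph products of groups are defined in the same way, and $C^*(\bigstar_\Gamma G_v)=\bigstar_\Gamma C^*(G_v)$.

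A graph is \emph{chordal} if it has no induced cycle $C_n$ with $n\geq4$. A vertex is \emph{simplicial} if its neighbors are pairwise adjacent. We will use the following two results.

\begin{thm}[{\cite[Theorems 8 and 9]{spaas}}]\label{spaasthm}
Let $\ms{C}$ be admissible or equal to \textbf{\emph{matrix}}. Let $\Gamma$ be chordal, and let $S$ be a possibly empty set of pairwise nonadjacent simplicial vertices. If the separable algebras $\mc{A}_v$ are $\ms{C}$-tracially stable for $v\in S$ and commutative for $v\notin S$, then $\bigstar_\Gamma\mc{A}_v$ is $\ms{C}$-tracially stable.
\end{thm}

\begin{thm}[{\cite[Theorem B]{ioana}, \cite[Theorem E]{ioaspa}}]\label{square}
The algebra $C^*(\mb{F}_2\times\mb{F}_2)$, where $\mb{F}_2$ is the free group of rank two, is neither flexibly stable nor \textbf{\emph{II}}$_1$-tracially stable.
\end{thm}

\section{Expanding representations over a cycle}\label{exp}

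Fix $n\geq5$ and identify the vertices of $C_n$ with $\mb{Z}/n$. Two distinct nonadjacent vertices are called \emph{distant}. We order each distant pair $(i,j)$, once and for all, so that
\[I=I(i,j):=\{i+1,\dots,j-1\}\]
is the interior of a shortest arc joining them. Then $1\leq|I|\leq n-4$. For an additive family $(z_l)$ we write $z_I=\sum_{l\in I}z_l$.

Let $p$ be a large prime, $\mb{F}$ the field with $p$ elements, and $\psi(t)=e^{2\pi\sqrt{-1}\,t/p}$.

\subsection{The construction}

\begin{lem}\label{linear}
For all large $p$ there are a finite-dimensional $\mb{F}$-vector space $V_0\neq0$, operators $\nu_j$ on $V_0$ with kernels $K_j$, and distinct scalars $\lambda_j$ $(j\in\mb{Z}/n)$ with the following properties.
\begin{enumerate}
\item $\nu_j^2=0$, $\nu_j\nu_{j+1}=\nu_{j+1}\nu_j$, and $\nu_i-\nu_j$ is invertible for distant $i,j$.
\item $K_j=\nu_jV_0$, $V_0=K_i\oplus K_j$ for distant $i,j$, and $K_i\not\subset K_j$ for $i\neq j$.
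\item For every set $J$ of four vertices, the map
\[\Xi(h)=\sum_j(h_j,\ \lambda_jh_j,\ \nu_jh_j,\ \lambda_j\nu_jh_j)\]
is a bijection $V_0^J\to V_0^4$. The same holds for the map $\Xi'$ defined by the transposes of the $\nu_j$ on $V_0^*$.
\end{enumerate}
\end{lem}

\begin{proof}
On the exterior algebra of $\mb{F}^n$, let $c_j$ be exterior multiplication by the $j$th basis vector plus the contractions by the $i$th coordinate for all $i<j$ distant from $j$. Then $c_ic_j+c_jc_i$ is $1$ for distant $i,j$ and $0$ otherwise, and $c_ic_j\neq0$ for $i\neq j$. On $(\mb{F}^2)^{\otimes n}$, let $\gamma_j$ act by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in factor $j$ and by $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ in factor $j+1$. Adjacent $\gamma_j$ anticommute and distant ones commute. Put $\nu_j=c_j\otimes\gamma_j$, so that $\dim V_0=4^n$. For distant $i,j$ we have $(\nu_i-\nu_j)^2=-1\otimes\gamma_i\gamma_j$, and (1) follows. Each $K_j$ has at least half the dimension of $V_0$, distant kernels meet trivially, and $\nu_j\nu_i\neq0$ for $i\neq j$. This gives (2).

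The determinants in (3) are polynomials in the $\lambda_j$ of degree bounded in terms of $n$, so it suffices to show that none vanishes identically. List $J$ in cyclic order and give the $\lambda_j$ the values $0,1,0,1$. The system $\Xi(h)=0$ then splits into two systems $h_i+h_j=\nu_ih_i+\nu_jh_j=0$ with $i,j$ distant. By (1) these have only the zero solution. The same applies to $\Xi'$.
\end{proof}

Let $\mc{H}\subset V_0^n$ and $\mc{H}'\subset(V_0^*)^n$ be the kernels of $\Xi$ and $\Xi'$. Put
\[L_0=\mb{F},\qquad L_1=\mc{H}\oplus\mc{H}',\qquad L_2=\mb{F}^{d},\quad\text{where } d=\dim(L_0\oplus L_1)\geq3.\]
Let $L=L_0\oplus L_1\oplus L_2$, $X_r=L_r^2$ and $X=L^2=X_0\oplus X_1\oplus X_2$. For $x=(x',x'')\in L^2$, let $\beta(x)$ be the $L_0$-component of $x''$, and define
\[\ell_j(x)=x'+\lambda_jx'',\qquad A_j=\ker\ell_j,\qquad G=\bigstar_{C_n}A_j.\]
Then $X=A_i\oplus A_j$ for $i\neq j$. Let $\epsilon_j$ be the element of $A_j\cap X_0$ with $\beta(\epsilon_j)=1$.

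For $k\geq4$ let $V=V_0^{\mb{Z}/k}$. We call the elements of $\mb{Z}/k$ \emph{sites}, and write $h[r]\in V$ for the vector with entry $h$ at site $r$ and $0$ elsewhere. Define $N_j(h[r])=(\nu_jh)[r+1]$. Note that $G$ does not depend on $k$. It acts on $\mc{K}=\ell^2(X\times V)$ by
\[\pi_0(a)\ket{x,v}=\ket{x+a,(1+\beta(a)N_j)v},\qquad a\in A_j.\]

We twist $\pi_0$ by four families of functions on $X$. Let $h_j(x)\in V_0$ and $h_j'(x)\in V_0^*$ be the $j$th entries of the $\mc{H}$- and $\mc{H}'$-components of $\ell_j(x)$. Define $z_j(x)\in V$ and $\zeta_j(x)\in V^*$ by
\[z_j(x)=(1+\beta(x)N_j)\,h_j(x)[0],\qquad \zeta_j(x)(v)=h_j'(x)\big(((1-\beta(x)N_j)v)_3\big).\]
The definitions of $\mc{H}$ and $\mc{H}'$ give $\sum_jz_j=0$ and $\sum_j\zeta_j=0$. Next, for $y\in L_0\oplus L_1\cong\mb{F}^d$ and $m\in L_2$, let
\[F(y,m)=\sum_{\alpha\in\mb{Z}/d}\big(y_\alpha m_\alpha^{n-4}m_{\alpha+1}+m_\alpha^{n-2}\big),\qquad f_j(x)=\frac{F(\ell_j(x))}{\prod_{i\neq j}(\lambda_j-\lambda_i)}.\]
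As $F$ has degree $n-2$, Lagrange interpolation gives $\sum_jf_j=0$. The last family is a parameter.

\begin{dfn}
A \emph{cocycle} is a family $\delta=(\delta_j)$ of polynomial maps $X_0\to V$ of degree at most $2$, whose values vanish at sites $2$ and $3$, such that
\[\sum_j\delta_j=0\qquad\text{and}\qquad\delta_j(x+t\epsilon_j)=(1+tN_j)\delta_j(x).\]
It is \emph{essential} for the distant pair $(i,j)$ if the quadratic part $\omega$ of $\delta_I$ satisfies $N_j\omega(\epsilon_i)\neq0$ or $N_i\omega(\epsilon_j)\neq0$.
\end{dfn}

Regard each $\delta_j$ as a function on $X$ through the projection onto $X_0$, and put
\[u_j^\delta\ket{x,v}=\psi\big(f_j(x)+\zeta_j(x)(v)\big)\ket{x,v+z_j(x)+\delta_j(x)}.\]
The functionals $\zeta_j(x)$ read only sites $2$ and $3$, where all $z_l(x)$ and $\delta_l(x)$ vanish. Hence the unitaries $u_j^\delta$ commute, and their product is $1$. Since $\ell_j$ is $A_j$-invariant and $N_j^2=0$, the unitary $u_j^\delta$ commutes with $\pi_0(A_j)$. So with $g_j^\delta=u_1^\delta\cdots u_j^\delta$ we may define
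\[\pi^\delta(a)=g_j^\delta\,\pi_0(a)\,(g_j^{\delta})^*=g_{j-1}^\delta\,\pi_0(a)\,(g_{j-1}^{\delta})^*,\qquad a\in A_j.\]
Both $A_j$ and $A_{j+1}$ are conjugated by $g_j^\delta$, so $\pi^\delta$ is a representation of $G$.

\begin{lem}\label{labels}
Let $(i,j)$ be distant, let $j_0$ be a vertex with $I\neq\{j_0\}$, and let $r,r+1$ be sites other than $2,3$. There is a cocycle $\delta$ with $\delta_{j_0}=0$ that is essential for $(i,j)$ and whose quadratic part is supported at site $r+1$.
\end{lem}

\begin{proof}
Let $J$ consist of one vertex $l\in I\setminus\{j_0\}$ and three vertices outside $I\cup\{j_0\}$. Since $J$ spans a forest, some $o\in J\setminus\{l\}$ has at most one neighbor in $J$. Put $J'=J\setminus\{o\}$. By Lemma \ref{linear}(2) there is $\kappa\notin K_o$ that lies in $K_m+K_o$ for each $m\in J'$.

Regard the $\ell_m$ as linear forms on $X_0$. There is a relation $\sum_{m\in J'}c_m\ell_m=0$ with all $c_m\neq0$. Choose $\kappa_m\in K_m$ congruent to $c_m\kappa$ modulo $K_o$, and put
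\[\omega_m=\ell_o\ell_m\kappa_m\quad(m\in J'),\qquad \omega_o=-\sum_{m\in J'}\omega_m.\]
For every $m\in J$, including $o$, the map $\omega_m$ is $\ell_m$ times a $K_m$-valued linear map. Thus $\omega_m=\beta\ell_m\nu_mh_m+\ell_m^2\kappa_m'$ for some $h_m\in V_0$ and $\kappa_m'\in K_m$. By Lemma \ref{linear}(3), the first two components of $\Xi$ define an injection $\bigoplus_{m\in J}K_m\to V_0^2$, which is onto by dimension. So after changing each $h_m$ by an element of $K_m$, we have $\sum_{m\in J}\ell_mh_m=0$. Then
\[\delta_m=(\ell_mh_m)[r]+\omega_m[r+1]=(1+\beta N_m)\big((\ell_mh_m)[r]+(\ell_m^2\kappa_m')[r+1]\big)\]
for $m\in J$, and $\delta_m=0$ otherwise, defines a cocycle.

The quadratic part of $\delta_I$ is $(\ell_o\ell_l\kappa_l)[r+1]$, and $\kappa_l\notin K_o$. If $o=j$, then $\nu_j\kappa_l\neq0$ and $\ell_o\ell_l$ does not vanish at $\epsilon_i$. The case $o=i$ is symmetric. Otherwise $\ell_o\ell_l$ vanishes at neither $\epsilon_i$ nor $\epsilon_j$, and $\kappa_l\notin K_i\cap K_j=0$. In each case $\delta$ is essential.
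\end{proof}

\subsection{The expansion estimate}
For a distant pair, put $A_I=A_l$ if $I=\{l\}$, and $A_I=0$ if $|I|\geq2$. Let $\mc{D}_I$ be the linear span of $\pi_0(A_I)$.

\begin{prop}\label{angle}
Given $\theta>0$, the following holds for all large $p$ and all $k\geq4$. Let $\delta,\delta'$ be cocycles. Let $P_j$ be the Hilbert--Schmidt orthogonal projection of $B(\mc{K})$ onto $\{Y:\pi^\delta(a)Y=Y\pi^{\delta'}(a)\text{ for }a\in A_j\}$, and let $(i,j)$ be distant.
\begin{enumerate}
\item If $\delta_l=\delta'_l$ for all $l\in I$, then $\|P_iP_j-Q\|\leq\theta$, where $Q$ is the projection onto $g_i^\delta\mc{D}_I(g_i^{\delta'})^*$.
\item If $\delta-\delta'$ is essential for $(i,j)$, then $\|P_iP_j\|\leq\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E_j$ be the average of $\operatorname{Ad}\pi_0(a)$ over $a\in A_j$. It is the product of the commuting averages $E_j^r$ over $A_j\cap X_r$, $r=0,1,2$. Put
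\[U(Y)=\Big(\prod_{l\in I}u_l^\delta\Big)Y\Big(\prod_{l\in I}u_l^{\delta'}\Big)^*,\qquad\Delta=\delta_I-\delta_I'.\]
The unitary $Y\mapsto g_i^\delta Y(g_i^{\delta'})^*$ conjugates $E_iUE_jU^*$ to $P_iP_j$. In case (1), each of $E_i,E_j,U$ fixes $\mc{D}_I$ pointwise. So we must show that $\|E_iUE_j\|\leq\theta$, on $\mc{D}_I^\perp$ in case (1) and everywhere in case (2).

All three maps preserve the mutually orthogonal subspaces
\[\mc{L}_\eta=\operatorname{span}\{\kb{x+\eta}{x}:x\in X\}\otimes B(\ell^2V),\qquad\eta\in X.\]
For $\eta\in A_I$, left multiplication by $\pi_0(\eta)$ commutes with them and carries $\mc{L}_0$ onto $\mc{L}_\eta$. It therefore suffices to treat $\eta\notin A_I$ and $\eta=0$.

\medskip
\noindent\textbf{Case I}: $\eta\notin A_I$. Write $\mc{L}_\eta$ as $\ell^2(X_2)$ tensored with the remaining factors. Then $U$ is multiplication by $\psi(R(x))$, where $R(x)=f_I(x+\eta)-f_I(x)$, followed by a unitary on the remaining factors. So it suffices to bound $E_i^2\,\psi(R)\,E_j^2$ on $\ell^2(X_2)$ for fixed $x_0\in X_0$ and $x_1\in X_1$.

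In the coordinates $s=\ell_i(x_2)$, $s'=\ell_j(x_2)$, this operator has the same norm as the matrix $|L_2|^{-1}\psi(R(s,s'))$. Comparing with the Schatten $4$-norm, the fourth power of this norm is at most the mean of $\psi(R')$, where
\[R'=R(s_1,s_1')-R(s_1,s_2')-R(s_2,s_1')+R(s_2,s_2').\]

We claim that $R'$ is not constant. The polynomial $R$ has degree at most $n-3$ in $x_2$. Its part of degree $n-3$ is $\sum_{l\in I}R_l(\alpha_ls+\alpha_l's')$, where $\ell_l=\alpha_l\ell_i+\alpha_l'\ell_j$, and $R_l$ is a nonzero multiple of the derivative of $F$ in the direction $\ell_l(\eta)$, restricted to $L_2$. The monomials $m_\alpha^{n-4}m_{\alpha+1}$ and $m_\alpha^{n-3}$ are all distinct, so $R_l\neq0$ whenever $\ell_l(\eta)\neq0$. As $\eta\notin A_I$, we can choose $m\in L_2$ with some $R_l(m)\neq0$. Substituting $s=tm$, $s'=t'm$ gives
\[\sum_{l\in I}R_l(m)(\alpha_lt+\alpha_l't')^{n-3}.\]
The $(n-3)$rd powers of $|I|+2\leq n-2$ pairwise nonproportional binary linear forms are linearly independent. So this sum is not a combination of $t^{n-3}$ and $t'^{\,n-3}$. Hence $R$ has a monomial involving both $s$ and $s'$, which proves the claim.

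For a polynomial of degree $D$ with $1\leq D<p$, in any number of variables, Weyl differencing bounds the modulus of the mean of $\psi(R')$ by $((D-1)/p)^{2^{1-D}}$. Here $D\leq n-3$, so this case holds for large $p$.

\medskip
\noindent\textbf{Case II}: $\eta=0$. On $\ell^2V$ let $\mathsf{X}(v)$ be translation by $v$ and $\mathsf{Z}(\xi)$ multiplication by $\psi\circ\xi$. The operators $\kb{x}{x}\otimes\mathsf{X}(v)\mathsf{Z}(\xi)$ form an orthogonal basis of $\mc{L}_0$, indexed by $X\times V\times V^*$. An element $a\in A_j$ permutes this basis by
\begin{equation}\label{act}
(x,v,\xi)\mapsto\big(x+a,\ (1+\beta(a)N_j)v,\ \xi\circ(1-\beta(a)N_j)\big).
\end{equation}
The map $U$ sends $(x,v,\xi)$ to $(x,v+\Delta(x),\xi)$, with the phase
\begin{equation}\label{phase}
\psi\big(\zeta_I(x)(v)-\xi(z_I(x))-\xi(\delta_I'(x))\big).
\end{equation}
Nothing here depends on $x_2$, and $E_i^2E_j^2$ is the projection onto the constants in $\ell^2(X_2)$. So we may discard $X_2$.

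Let $\Omega=X_0\times V\times V^*$ and $\sigma(x,v,\xi)=(x,v+\Delta(x),\xi)$. In case (1), the part with $(v,\xi)=0$ is invariant, and on it $E_iUE_j$ is the projection onto the scalars. In that case we delete $X_0\times\{(0,0)\}$ from $\Omega$.

\smallskip
\emph{Step 1: a bipartite graph.} For $w=(x,v,\xi)\in\Omega$ and $l\in I$, define a linear form on $V_0\oplus V_0^*$ by
\[\Phi_l(w)(h,h')=h'\big(((1-\beta(x)N_l)v)_3\big)-\xi\big((1+\beta(x)N_l)h[0]\big).\]
Up to a factor depending only on $w$, the phase \eqref{phase} is $\psi$ of the linear form
\[x_1\mapsto\sum_{l\in I}\Phi_l(w)\big(h_l(x_1),h_l'(x_1)\big)\]
on $X_1$. Write this form uniquely as $\mu_w\circ\ell_i-\mu_w'\circ\ell_j$ with $\mu_w,\mu_w'\in L_1^*$.

The range of $E_j$ has an orthonormal basis of normalized functions $\psi(\mu'\circ\ell_j)\otimes1_{O'}$, where $\mu'\in L_1^*$ and $O'$ is an orbit of $\mb{F}\epsilon_j$ in $\Omega$. Each orbit has $p$ points. The range of $E_i$ has a similar basis indexed by pairs $(\mu,O)$. Form a bipartite graph on these two index sets, with one edge for each $w\in\Omega$, joining $(\mu_w',\mb{F}\epsilon_j\cdot w)$ to $(\mu_w,\mb{F}\epsilon_i\cdot\sigma w)$. Its degrees are at most $p$. The matrix of $E_iUE_j$ is dominated entrywise by $p^{-1}$ times its biadjacency matrix.

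We will show that this graph has no nonempty subgraph of minimum degree at least $4$. Granting this, remove vertices of degree at most $3$ one at a time, assigning each edge to the endpoint removed first. This splits the biadjacency matrix into two matrices, one with row sums at most $3$ and one with column sums at most $3$. By the Schur test, $\|E_iUE_j\|\leq2\sqrt{3/p}$, which finishes the proof.

\smallskip
\emph{Step 2: a level set contains an orbit.} Suppose that $\Omega'\subset\Omega$ is the edge set of a nonempty connected subgraph of minimum degree at least $4$. Fix $l\in I$. Consider the subspace of $L_1$ on which the entries indexed by $I\setminus\{l\}$ vanish. At least four vertices lie outside $I$, so by Lemma \ref{linear}(3) the $l$th entry maps this subspace onto $V_0\oplus V_0^*$. On it, $\mu_w$ and $\mu'_w$ are fixed nonzero multiples of $\Phi_l(w)$ composed with that map. Hence edges with a common endpoint have the same $\Phi_l$, and $\Phi_l$ has a constant value $\phi$ on $\Omega'$.

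Let $H=\mb{F}\epsilon_i*\mb{F}\epsilon_j$ act on $\Omega$, with $\mb{F}\epsilon_j$ acting by \eqref{act} and $a\in\mb{F}\epsilon_i$ acting by $\sigma^{-1}a\sigma$. Each $g\in H$ translates $x$, and acts on $(v,\xi)$ by a linear map followed by the addition of a polynomial in $x$ of degree at most $2$. So for $g\in H$, $w\in\Omega$ and $\epsilon\in\{\epsilon_i,\epsilon_j\}$, the function
\[t\mapsto\Phi_l\big(g\cdot(t\epsilon)\cdot w\big)\]
is a polynomial of degree at most $3$. If $w\in\Omega'$, then $(t\epsilon)\cdot w\in\Omega'$ for at least four values of $t$. Thus if $\Phi_l=\phi$ on $g\Omega'$, the same holds on $g\cdot(t\epsilon)\cdot\Omega'$ for every $t$. By induction on word length, $\Phi_l$ is constant on an entire $H$-orbit $\mc{O}$.

\smallskip
\emph{Step 3: the orbit is the graph of a function.} The orbit $\mc{O}$ projects onto $X_0$. Let $(v,\xi)$ be the difference of two of its points over the same $x$. For every alternating sequence $N^{(1)},\dots,N^{(m)}$ in $\{N_i,N_j\}$ and all $t_1,\dots,t_m\in\mb{F}$, we get
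\[\Big(\big(1-(\beta(x)+t_1+\dots+t_m)N_l\big)(1+t_mN^{(m)})\cdots(1+t_1N^{(1)})v\Big)_3=0.\]
The coefficient of $t_1^2t_2\cdots t_m$ shows that $(N_lN^{(m)}\cdots N^{(1)}v)_3=0$ for all $m\geq1$. Words in $N_i,N_j$ that do not alternate are zero. So the coefficient of $t_1\cdots t_m$ now shows that $(N^{(m)}\cdots N^{(1)}v)_3=0$ for all $m\geq2$. Hence
\[(\nu_i-\nu_j)^mv_{3-m}=((N_i-N_j)^mv)_3=0\qquad(m\geq2),\]
and $v=0$. The same two coefficients give $\xi((N_i-N_j)^mh[0])=0$ for all $h$ and all $m\geq2$, so $\xi=0$. Thus $\mc{O}$ is the graph of a function $x\mapsto(v(x),\xi(x))$.

\smallskip
\emph{Step 4: contradiction.} In case (1) we have $\Delta=0$, so $1+N_i$ and $1+N_j$ commute on $v(x)$. Then $N_iN_jv(x)=N_jN_iv(x)$ lies in $\ker N_i\cap\ker N_j=0$. Hence $(N_i-N_j)^2v(x)=0$ and $v(x)=0$. Likewise $\xi(x)=0$. But these points were deleted from $\Omega$.

In case (2), put $v'=v+\Delta$. The invariance of $\mc{O}$ gives
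\[\Delta(s\epsilon_i+s'\epsilon_j)=(1+sN_i)\,v'(s'\epsilon_j)-(1+s'N_j)\,v(s\epsilon_i).\]
Write both sides as polynomials of degree less than $p$ in each variable, and let $\omega$ be the quadratic part of $\Delta$. The coefficient of $s^2$ is $\omega(\epsilon_i)$, so the right side shows that the coefficient of $s^2s'$ is $N_j\omega(\epsilon_i)$. Since $\Delta$ has degree at most $2$, this is zero. Symmetrically $N_i\omega(\epsilon_j)=0$. This contradicts the assumption that $\delta-\delta'$ is essential.
\end{proof}

\section{Commuting relations that do not lift}

Until \S\S\ref{mainresult} we keep $n\geq5$. Fix $0<\theta<(n-3)^{-2}$ and a prime $p$ as in Proposition \ref{angle}. This fixes the group $G$.

\subsection{Local rigidity}\label{rig}
For each $T$, let $M$ be a finite factor, $e\in M$ a projection, and $\pi$ a homomorphism from $G$ to the unitary group of $eMe$. Let $(e_s)_{s\in\mc{S}}$ be a finite partition of $e$ into projections commuting with $\pi(G)$. Let $E_j$ and $E_{ij}$ be the conditional expectations of $eMe$ onto $\pi(A_j)'\cap eMe$ and onto $\mc{N}_{ij}=\pi(A_i\cup A_j)'\cap eMe$. We assume that for some $C$ independent of $T$, every distant pair satisfies the following.
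\begin{enumerate}
\item[(a)] $\|E_iE_j-E_{ij}\|\leq\theta$ on $L^2(eMe)$.
\item[(b)] $\mc{N}_{ij}$ commutes with $\pi(A_l)$ for all $l\in I$.
\item[(c)] $\mc{N}_{ij}$ is finite dimensional, and $\sum_{s:\,e_sf\neq0}\tau(e_s)\leq C\tau(f)$ for every projection $f\in\mc{N}_{ij}$.
\end{enumerate}

\begin{prop}\label{rigid}
Assume \emph{(a)--(c)}. Let $\rho$ be a sequence of homomorphisms from $G$ to the unitary groups of the factors $M$, with $\|\rho(g)-\pi(g)\|_2\to0$ for all $g\in G$. Then there are partial isometries $W\in Me$ such that $\|W-1\|_2\to0$ and $\rho(g)W=W\pi(g)$ for all $g\in G$.
\end{prop}

\begin{proof}
Note that $\tau(e)\to1$. Let $G$ act on $L^2(M)e$ by $Y\mapsto\rho(g)Y\pi(g)^*$, and hence on the Hilbert space ultraproduct $\mc{V}$ of these spaces. In either setting, let $P_j$ be the projection onto the $A_j$-fixed vectors. Then $P_j$ commutes with $P_{j+1}$.

Let $\mc{V}_b\subset\mc{V}$ be the closure of the sequences that are bounded in operator norm. It is invariant, and it is the $L^2$-space of the tracial ultraproduct of the algebras $eMe$, with $G$ acting by $\operatorname{Ad}\pi$. Let $Q_{ij}$ be the projection of $\mc{V}$ onto the closure of the bounded sequences from $\mc{N}_{ij}$. By (b),
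\begin{equation}\label{arc}
Q_{ij}\leq P_l\qquad\text{for } l\in I\cup\{i,j\}.
\end{equation}
Call $Y\in\mc{V}$ \emph{spread} if it is represented by a sequence with $\|Ye_s\|_2^2\leq\tau(e_s)$ for all $s$.

\smallskip
\emph{Step 1.} We claim that for distant $i,j$ and spread vectors $Y\in P_i\mc{V}$, $Y'\in P_j\mc{V}$,
\begin{equation}\label{key}
|\langle Y,Y'\rangle-\langle Q_{ij}Y,Q_{ij}Y'\rangle|\leq\sqrt\theta\,\|Y\|\,\|Y'\|.
\end{equation}
Write $Y=Y_b+Z$ and $Y'=Y_b'+Z'$ according to $\mc{V}=\mc{V}_b\oplus\mc{V}_b^\perp$. By (a), the components in $\mc{V}_b$ satisfy \eqref{key}, even with constant $\theta$. By Cauchy--Schwarz it remains to show $|\langle Z,Z'\rangle|\leq\sqrt\theta\,\|Z\|\|Z'\|$.

The truncations $Y1_{[0,t]}(|Y|)$ converge in $\mc{V}$ to $Y_b$ as $t\to\infty$. So if $t_T\to\infty$ slowly enough, $Z$ is represented by $Y1_{(t_T,\infty)}(|Y|)$. For this representative, $\|Z\|_1\to0$ and $Z^*Z\leq Y^*Y$. By (c), $\|Yf\|_2^2\leq C\tau(f)$ for all projections $f\in\mc{N}_{ij}$. Therefore
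\[\|E_{ij}(|Z|)\|^2\leq\|E_{ij}(Y^*Y)\|\leq C,\qquad \|E_{ij}(|Z|)\|_2^2\leq\sqrt C\,\|Z\|_1\to0.\]
As $Z\in P_i\mc{V}$ and $|\rho(a)Z\pi(a)^*|=\pi(a)|Z|\pi(a)^*$, the Powers--St\o rmer inequality gives $\||Z|-E_i(|Z|)\|_2\to0$. The same holds for $Z'$ and $E_j$. So (a) yields
\[\lim\tau(|Z||Z'|)\leq\theta\,\|Z\|\|Z'\|.\]
Finally, the polar decompositions and H\"older's inequality give
\[|\tau(Z'^*Z)|\leq\big\||Z|^{1/2}|Z'|^{1/2}\big\|_2\,\big\||Z|^{1/2}\big\|_4\,\big\||Z'|^{1/2}\big\|_4=\big(\tau(|Z||Z'|)\,\|Z\|_2\|Z'\|_2\big)^{1/2}.\]
This proves \eqref{key}.

\smallskip
\emph{Step 2.} For each $T$ define
\[\partial:\bigoplus_jP_jP_{j+1}L^2(M)e\to\bigoplus_jP_jL^2(M)e,\qquad(\partial Y)_j=Y_j-Y_{j-1}.\]
Then $(\partial^*w)_j=P_jP_{j+1}(w_j-w_{j+1})$, and both maps commute with right multiplication by each $e_s$. Given positive numbers $c_T\to0$, let $\Pi$ be the spectral projection of $\partial^*\partial$ for $(0,c_T]$. Call $s$ \emph{bad} if the range of $\Pi$ contains a vector $Y=Ye_s\neq0$. We claim that $\sum_{s\text{ bad}}\tau(e_s)\to0$.

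For each bad $s$, scale such a $Y$ so that $w^s=\partial Y$ has $\|w^s\|^2=\tau(e_s)$. Then $\|\partial^*w^s\|^2\leq c_T\tau(e_s)$. Let $w=\sum_{s\text{ bad}}w^s$. Its components define spread vectors $w_j\in P_j\mc{V}$ with
\[\sum_jw_j=0,\qquad P_jP_{j+1}w_j=P_jP_{j+1}w_{j+1}.\]
The second identity gives $\langle w_j,w_{j+1}\rangle=\|P_jP_{j+1}w_j\|^2\geq0$. Together with \eqref{arc}, it also gives $Q_{ij}w_i=Q_{ij}w_{i+1}=\dots=Q_{ij}w_j$ for distant $i,j$. Each vertex is distant from $n-3$ others, so \eqref{key} implies
\[0=\Big\|\sum_jw_j\Big\|^2\geq\big(1-(n-3)\sqrt\theta\big)\sum_j\|w_j\|^2.\]
Hence $w=0$ in the ultraproduct, which is the claim.

\smallskip
\emph{Step 3.} Let $Y_j=P_jP_{j+1}e$. These are contractions with $\|Y_j-e\|_2\to0$, so $\|\partial Y\|\to0$. Apply Step 2 with $c_T=\|\partial Y\|+1/T$. The spectral component of $Y$ in $(c_T,\infty)$ has squared norm at most $\|\partial Y\|^2/c_T\to0$. The component $\Pi Y$ has squared norm at most $n\sum_{s\text{ bad}}\tau(e_s)\to0$. So $Y$ is asymptotically in $\ker\partial$, which consists of the constant families of $G$-fixed vectors.

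We obtain $G$-fixed vectors $Y_\infty\in L^2(M)e$ with $\|Y_\infty-e\|_2\to0$. Let $Y_\infty=W|Y_\infty|$ be the polar decomposition. Then $W$ intertwines $\pi$ and $\rho$, and $\|W-Y_\infty\|_2\leq\|e-|Y_\infty|\|_2\to0$.
\end{proof}

\subsection{The obstruction}\label{obs}
For $T\geq5$, identify $\mb{Z}/T$ with $\{0,\dots,T-1\}$ and take real variables $y(a,b)$, $a,b\in\mb{Z}/T$. For each $(a,b)$ with $0<a<T-1$ and $b\notin\{0,a\}$, consider the equations
\begin{align}
y(a+b,b)&=y(a,b)+y(b,a)-\lfloor(a+b)/T\rfloor,\label{e1}\\
y(a,a+b)&=y(a,b),\label{e2}\\
y(a+1,b)&=y(a,b).\label{e3}
\end{align}
The assignment $\bar y(a,b)=a/T$ solves \eqref{e1} and \eqref{e2}, and misses \eqref{e3} by exactly $1/T$.

\begin{lem}\label{nosol}
No sequence of real assignments solves all but $o(T^2)$ of these equations.
\end{lem}

\begin{proof}
Suppose $y$ does, and put $B(a,b)=\big((y-\bar y)(a,b),(y-\bar y)(b,a)\big)\in\mb{R}^2$. By \eqref{e1} and \eqref{e2}, for all but $o(T^2)$ pairs we have
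\[B(a+b,b)=\begin{pmatrix}1&1\\0&1\end{pmatrix}B(a,b),\qquad B(b,a)=\begin{pmatrix}0&1\\1&0\end{pmatrix}B(a,b).\]
Restrict the uniform probability measure on $(\mb{Z}/T)^2$ to $\{B\neq0\}$, push it to the real projective line by $B$, and take the weak limit. The result is a finite measure invariant under both matrices. Invariance under the first confines it to the point $[1:0]$, which the second moves. So the measure is zero. Thus $y=\bar y$ at all but $o(T^2)$ pairs, and most equations \eqref{e3} fail.
\end{proof}

A \emph{slot} is a pair consisting of an equation and a variable occurring in it. Let $\mc{S}$ be the set of slots. The variables in any one equation are distinct, and each variable lies in at most $7$ slots.

Attach to each slot $s$ a subset $S_s\subset\{1,2,3\}$ as follows. Both slots of \eqref{e2} or \eqref{e3} get $\{1\}$. In \eqref{e1}, the variables $y(a,b),y(b,a),y(a+b,b)$ get $\{1\},\{2\},\{1,2\}$ if $a+b<T$, and $\{2,3\},\{1,3\},\{3\}$ otherwise. Write $y(s)$ for the value of the variable of $s$. These choices have two properties.
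\begin{itemize}
\item An equation holds if some probability measure $\mu$ on $\{1,2,3\}$ satisfies $\mu(S_s)=y(s)$ for all of its slots.
\item There are probability measures $\mu_s$, depending only on the equation of $s$, with $|\mu_s(S_s)-\bar y(s)|\leq1/T$.
\end{itemize}

By a \emph{$q$-partition} we mean a $q$-tuple of projections, possibly zero, with sum $1$.

\begin{thm}\label{cycle}
Let $n\geq5$. There are $q\in\mb{N}$, a sequence of matrix algebras $M_T$, and $q$-partitions $\mc{P}_1,\dots,\mc{P}_n$ in $M_T$ with the following properties.
\begin{enumerate}
\item $\mc{P}_l$ commutes with $\mc{P}_{l+1}$ for $l\neq1$, and the commutators between $\mc{P}_1$ and $\mc{P}_2$ have operator norm $O(T^{-1/2})$.
\item No enlargement contains $q$-partitions that commute according to $C_n$ and whose $\|\cdot\|_2$-distance from the $\mc{P}_l$ tends to $0$.
\end{enumerate}
The same holds with II$_1$-factors in place of matrix algebras.
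\end{thm}

\begin{proof}
\emph{Step 1: encoding the equations.} We work first on $\ell^2(\mc{S})\otimes\mb{C}^3$. Let $\mc{M}_1\subset B(\ell^2\mc{S})$ be spanned by the $\kb{s}{s'}$ with $s,s'$ having the same variable, and $\mc{M}_3$ by those with $s,s'$ having the same equation. For other $l$, let $\mc{M}_l$ be the diagonal algebra.

Let $D_1,D_2,D_3$ be the coordinate projections of $\mb{C}^3$ and $D(S)=\sum_{\alpha\in S}D_\alpha$. Let $\xi_s=(\mu_s(\alpha)^{1/2})_\alpha\in\mb{C}^3$, and write
\[\xi_s=\mu_s(S_s)^{1/2}\eta_s+(1-\mu_s(S_s))^{1/2}\eta_s'\]
with unit vectors $\eta_s$ in the range of $D(S_s)$ and $\eta'_s$ in its kernel. Define the following projections.
\begin{itemize}
\item $J_1$ projects onto the span of the vectors $\sum_s\ket{s}\otimes\eta_s$ and $\sum_s\ket{s}\otimes\eta_s'$, where each sum runs over the slots of one variable.
\item $J_2=\bigoplus_s\xi_s\xi_s^*$.
\item $J_3$ projects onto the functions $\mc{S}\to\mb{C}^3$ that depend only on the equation.
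\item $J_n=\bigoplus_sD(S_s)$.
\end{itemize}
Let $\mc{B}_l=(J_l,1-J_l,0)$ for $l\in\{1,2,3,n\}$, and $\mc{B}_l=(1\otimes D_\alpha)_\alpha$ for $4\leq l\leq n-1$. Then $\mc{B}_l$ is a $3$-partition in $\mc{M}_l\otimes\mb{M}_3$, and it commutes with $\mc{B}_{l+1}$ for $l\neq1$. Replacing $\mu_s(S_s)$ by $\bar y(s)$ in the formula for $\xi_s$ moves $J_2$ by $O(T^{-1/2})$ in norm and makes it preserve the range of $J_1$. So $\|[J_1,J_2]\|=O(T^{-1/2})$.

\smallskip
\emph{Step 2: attaching rigid representations.} For each equation and each distant pair with $I\neq\{1\}$, take a cocycle from Lemma \ref{labels} with $j_0=1$. For each variable and each distant pair with $I\neq\{3\}$, take one with $j_0=3$. Let $k$ be large, and use a different site $r$ every time. Let $\delta^s$ be the sum of all the cocycles attached to the equation and to the variable of $s$.

If $\kb{s}{s'}\in\mc{M}_l$, then $\delta_l^s=\delta_l^{s'}$. If $s\neq s'$, then $\delta^s-\delta^{s'}$ is essential for $(i,j)$ unless $I=\{l\}$ with $\kb{s}{s'}\in\mc{M}_l$. Indeed, it then has an essential summand, whose quadratic part sits at a site used by no other summand.

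Let $M_T=B(\ell^2(\mc{S})\otimes\mb{C}^3\otimes\mc{K})$, and put
\[e_s=\kb{s}{s}\otimes1\otimes1,\qquad\pi=\bigoplus_s1\otimes\pi^{\delta^s},\qquad g_l=\bigoplus_s1\otimes g_l^{\delta^s}.\]
The group $A_l\times A_{l+1}$ acts freely on $X\times V$, so
\[\Theta_l:B(\ell^2(\mc{S})\otimes\mb{C}^3)\otimes\mb{C}[A_l\times A_{l+1}]\to M_T,\qquad\Theta_l(b\otimes a)=g_l(b\otimes\pi_0(a))g_l^*,\]
is a trace preserving embedding. It agrees with $\Theta_{l-1}$ on $\mc{M}_l\otimes\mb{M}_3\otimes\mb{C}[A_l]$.

Apply Proposition \ref{angle} to each pair of slots. It gives condition (a) of \S\S\ref{rig}, and shows that
\[\mc{N}_{l-1,l+1}=\Theta_l(\mc{M}_l\otimes\mb{M}_3\otimes\mb{C}[A_l]),\qquad\mc{N}_{ij}=\ell^\infty(\mc{S})\otimes\mb{M}_3\otimes1\quad\text{if }|I|\geq2.\]
Condition (b) follows. A minimal projection of one of these algebras has trace at least $\tau(e_s)/(3|L|)$ and meets at most $7$ of the $e_s$. So (c) holds with $C=21|L|$.

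Let $\mc{P}_l$ consist of the projections $\Theta_l(b\otimes c)$, with $b\in\mc{B}_l$ and $c$ a minimal projection of $\mb{C}[A_l]$. Thus $q=3|L|$. Both $\mc{P}_l$ and $\mc{P}_{l+1}$ are computed by $\Theta_l$, so (1) follows from Step 1.

For the II$_1$ statement, keep $T$ fixed and replace $M_T$ by its tracial ultraproduct as $k\to\infty$. The domains of the $\Theta_l$ do not depend on $k$. So the embeddings $\Theta_l$, the description of the $\mc{N}_{ij}$, conditions (a)--(c) and assertion (1) all pass to this II$_1$-factor. The rest of the proof covers both cases.

\smallskip
\emph{Step 3: consequences of a correction.} Suppose (2) fails in an enlargement $\widehat M_T$, and let $e$ be the unit of $M_T$. The corrected partitions give a representation $\rho$ of $G$ with $\|\rho(g)-\pi(g)\|_2\to0$. They also give $3$-partitions $(\hat b)_{b\in\mc{B}_l}$ with $\|\hat b-\Theta_l(b\otimes1)\|_2\to0$. These commute according to $C_n$, and the $l$th one commutes with $\rho(A_{l\pm1})$. Let $W$ be given by Proposition \ref{rigid}.

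For $b\in\mc{B}_l$, both $W^*\hat bW$ and the right support of $(1-WW^*)\hat bW$ lie in $\mc{N}_{l-1,l+1}$. This support has trace at most $\tau(1-WW^*)\to0$. The projection $e-W^*W$ also lies in $\mc{N}_{l-1,l+1}$ and has trace tending to $0$. Call $s$ \emph{good} if $e_s$ is orthogonal to all of these at most $3n+1$ projections. By (c), all but $o(T^2)$ slots are good. For good $s$ and any $b,b'$ we have
\begin{equation}\label{mult}
W^*We_s=e_s,\qquad(W^*\hat b'W)(W^*\hat bW)e_s=W^*\hat b'\hat bWe_s.
\end{equation}

Define $\tilde b\in\mc{M}_l\otimes\mb{M}_3$ by applying the trivial character of $A_l$ to $\Theta_l^{-1}(W^*\hat bW)$. Since $|A_l|$ is fixed, $\|\tilde b-b\|_2\to0$. View $\tilde b$ as a matrix with entries $\tilde b(s,s')\in\mb{M}_3$. Applying $\Theta_l^{-1}$ and the trivial character of $A_l\times A_{l+1}$ to \eqref{mult}, we find for good $s$ that:
\begin{itemize}
\item the $s$th column of $[\tilde b,\tilde b']$ vanishes for $b\in\mc{B}_l$ and $b'\in\mc{B}_{l+1}$;
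\item for $l\neq1,3$, the entries $\tilde b(s,s)$, $b\in\mc{B}_l$, form a $3$-partition in $\mb{M}_3$.
\end{itemize}
Call a good slot $s$ \emph{very good} if $\|\tilde b(s,s')-b(s,s')\|<1/100$ for all $b$ and $s'$. All but $o(T^2)$ slots are very good.

\smallskip
\emph{Step 4: an exact solution.} Let $s$ be very good. Then $R_s=\tilde J_2(s,s)$ is a rank one projection. Commuting projections at distance less than $1$ are equal. So the partitions at $s$ coming from the vertices $4,\dots,n-1$ are all the same partition $(D_{s,\alpha})_\alpha$, and $\tilde J_n(s,s)=\sum_{\alpha\in S_s}D_{s,\alpha}$. Define a probability measure $\tilde\mu_s$ by
\[R_sD_{s,\alpha}R_s=\tilde\mu_s(\alpha)R_s.\]

Let $s,s'$ be very good with the same equation, and let $Z=\tilde J_3(s,s')$. Commutation with the vertices $2$ and $4$ gives $ZR_{s'}=R_sZ$ and $ZD_{s',\alpha}=D_{s,\alpha}Z$. Also $ZR_{s'}\neq0$, because $\|J_3(s,s')\xi_{s'}\|\geq1/3$. Hence $\tilde\mu_s=\tilde\mu_{s'}$.

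If instead $s,s'$ have the same variable, let $Z=\tilde J_1(s,s')$. Commutation with the vertices $2$ and $n$, together with $\|J_1(s,s')\xi_{s'}\|\geq1/7$, gives $\tilde\mu_s(S_s)=\tilde\mu_{s'}(S_{s'})$ in the same way.

We may therefore assign to each variable the value $\tilde\mu_s(S_s)$ at any of its very good slots, and $0$ if it has none. This solves every equation all of whose slots are very good, contradicting Lemma \ref{nosol}.
\end{proof}

\subsection{Main result}\label{mainresult}
To treat all cycles together, we restate Theorem \ref{square} in terms of partitions.

\begin{lem}\label{four}
There are a sequence of matrix algebras and $6$-partitions $\mc{P}_1,\dots,\mc{P}_4$ in them that asymptotically commute in $\|\cdot\|_2$ according to $C_4$ and satisfy Theorem \ref{cycle}\emph{(2)} with $n=4$. The same holds for II$_1$-factors.
\end{lem}

\begin{proof}
Let $(u_1,u_2)$ and $(v_1,v_2)$ be asymptotically commuting pairs of unitaries in $M_T$ witnessing Theorem \ref{square}. Put $(w_1,\dots,w_6)=(1,u_1,u_2,-1,-u_1,-u_2)$. In $\mb{M}_6\otimes M_T$, the matrices $r=(1/6)_{a,b}$ and $r'=(w_aw_b^*/6)_{a,b}$ are orthogonal projections. Let $\mc{P}_1=(e_{aa})_a$ and $\mc{P}_3=(r,r',1-r-r',0,0,0)$. Then
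\[e_{ab}=6e_{aa}re_{bb},\qquad e_{11}\otimes u_a=6e_{1,a+1}r'e_{11}.\]
Define $\mc{P}_2,\mc{P}_4$ from $v_1,v_2$ in the same way, using a second tensor factor $\mb{M}_6$. The four partitions asymptotically commute according to $C_4$.

Suppose they can be corrected in an enlargement. The corrections of $\mc{P}_1,\mc{P}_3$ and of $\mc{P}_2,\mc{P}_4$ generate two commuting von Neumann algebras. Matrix units and unitaries lift from tracial ultraproducts. So the first algebra contains matrix units $f_{ab}$ close to the $e_{ab}$, and unitaries of its $f_{11}$-corner close to $e_{11}\otimes u_a$. The second contains similar elements $f'_{ab}$ and unitaries for $v_1,v_2$.

This gives a representation of $\mb{F}_2\times\mb{F}_2$ in the corner of $f=f_{11}f_{11}'$, close to the given unitaries in the corner of $f_0=e_{11}\otimes e_{11}\otimes1$. After conjugating by unitaries tending to $1$, we may assume $f\leq f_0$ or $f\geq f_0$. In the II$_1$ case we can take $f\leq f_0$, since $\tau(f)\leq1/36$. Adding a trivial representation on $f_0-f$ when $f\leq f_0$, we obtain a lifting to an enlargement of $M_T$, a contradiction.
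\end{proof}

\begin{thm}\label{main}
For every finite simplicial graph $\Gamma$ there is $q\in\mb{N}$ with the following property. For each $v\in V\Gamma$, let $\mc{A}_v$ be a separable commutative $C^*$-algebra of dimension at least $q$. Then the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is chordal.
\item $\bigstar_\Gamma\mc{A}_v$ is $\ms{C}$-tracially stable for every admissible class $\ms{C}$.
\item $\bigstar_\Gamma\mc{A}_v$ is \textbf{\emph{matrix}}-tracially stable.
\item $\bigstar_\Gamma\mc{A}_v$ is flexibly stable.
\item $\bigstar_\Gamma\mc{A}_v$ is \textbf{\emph{II}}$_1$-tracially stable.
\end{enumerate}
Moreover, if $\Gamma$ is not chordal, then \emph{(2)--(5)} fail for arbitrary $C^*$-algebras $\mc{A}_v$ that each have at least $q$ one-dimensional representations.
\end{thm}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is Theorem \ref{spaasthm}. Taking for $\ms{C}$ the finite von Neumann algebras shows that (2) implies (3) and (5), and clearly (3) implies (4). It remains to show that (4) and (5) fail under the hypotheses of the last sentence.

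Choose an induced cycle $C_n\subset\Gamma$ with $n\geq4$. Take $q$ and the partitions $\mc{P}_j=(r_{j,\alpha})_{\alpha=1}^q$ from Theorem \ref{cycle} or Lemma \ref{four}, in matrix algebras for (4) and in II$_1$-factors for (5). For $j\in C_n$, choose distinct characters $\chi_{j,1},\dots,\chi_{j,q}$ of $\mc{A}_j$ and send $a\in\mc{A}_j$ to $\sum_\alpha\chi_{j,\alpha}(a)r_{j,\alpha}$. Send every other $\mc{A}_v$ to the scalars by a character. Since the cycle is induced, this defines a $*$-homomorphism from $\bigstar_\Gamma\mc{A}_v$ to the ultraproduct.

Suppose it lifts to $*$-homomorphisms $\rho_T$ into an enlargement. Choose self-adjoint $h_j\in\mc{A}_j$ with $\chi_{j,\alpha}(h_j)=\alpha$, and partition $\mb{R}$ into $q$ intervals, the $\alpha$th containing $\alpha$ in its interior. The corresponding spectral projections of the $\rho_T(h_j)$ form $q$-partitions that commute according to $C_n$. They are asymptotic to the $\mc{P}_j$, because $(\rho_T(h_j))_{\mc{U}}=\sum_\alpha\alpha\,(r_{j,\alpha})_{\mc{U}}$. This contradicts the choice of the $\mc{P}_j$.
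\end{proof}

The main theorem of \cite{atk} allows noncommutative algebras at certain vertices, and Theorem \ref{spaasthm} allows them at more. No further extension is possible.

\begin{cor}\label{wild}
Let $S\subset V\Gamma$. Suppose that $\bigstar_\Gamma\mc{A}_v$ is \textbf{\emph{matrix}}-tracially stable whenever the separable algebras $\mc{A}_v$ are \textbf{\emph{matrix}}-tracially stable for $v\in S$ and commutative for $v\notin S$. Then $\Gamma$ is chordal and $S$ consists of pairwise nonadjacent simplicial vertices.
\end{cor}

\begin{proof}
Take $\mc{A}_v=C(\mb{T})*C(\mb{T})$ for $v\in S$ and $\mc{A}_v=C(\mb{T})$ otherwise. The result is a graph product of copies of $C(\mb{T})$ over the graph $\Gamma'$ obtained by doubling each vertex of $S$ into two nonadjacent twins. By Theorem \ref{main}, $\Gamma'$ is chordal, and hence so is $\Gamma$. Two adjacent vertices of $S$, or a vertex of $S$ with two nonadjacent neighbors, would give an induced square in $\Gamma'$.
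\end{proof}

\section{The selective version of Lin's Theorem}\label{sellin}

Atkinson \cite{atk} showed that elements almost commuting according to a pincushion graph are near elements commuting according to it, in the trace norm. We can now say exactly which patterns of commutation have this property.

\begin{thm}
A finite simplicial graph $\Gamma$ is chordal if and only if the following holds. For every $\varepsilon>0$ there is $\delta>0$ such that, for every $N$ and all self-adjoint contractions $a_v\in\mb{M}_N$ with $\|[a_v,a_w]\|_2<\delta$ for adjacent $v,w$, there are self-adjoint $b_v\in\mb{M}_N$ commuting according to $\Gamma$ with $\sum_v\|a_v-b_v\|_2\leq\varepsilon$.

If $\Gamma=C_n$ with $n\geq5$, the statement fails even when $n-1$ of the commutators vanish and the remaining one is small in operator norm.
\end{thm}

\begin{proof}
By functional calculus the $b_v$ may be taken to be contractions. The usual ultraproduct argument then shows that the statement is equivalent to \textbf{matrix}-tracial stability of $\bigstar_\Gamma C([-1,1])$, so Theorem \ref{main} applies. For the last assertion, take $a_j=q^{-1}\sum_\alpha\alpha\,r_{j,\alpha}$ for the partitions of Theorem \ref{cycle}, and pass to spectral projections as in the proof of Theorem \ref{main}.
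\end{proof}

\section{Stability of right-angled groups}\label{groups}

A countable group is (flexibly) HS-stable in the sense of \cite{beclub} exactly when its full $C^*$-algebra is \textbf{matrix}-tracially (respectively, flexibly) stable. Applying Theorem \ref{main} to full group $C^*$-algebras gives the following.

\begin{cor}
A graph product of countably infinite abelian groups over $\Gamma$ is HS-stable if and only if it is flexibly HS-stable, if and only if $\Gamma$ is chordal. In particular, this holds for the right-angled Artin group of $\Gamma$.
\end{cor}

Theorem \ref{main} also applies to large finite vertex groups. Over $C_n$ with $n\geq5$, graph products of finite groups are word hyperbolic \cite{meier}.

\begin{cor}
Let $n\geq5$. For all large $m$, the hyperbolic group $\bigstar_{C_n}\mb{Z}/m$ and the hyperbolic right-angled Coxeter group $\bigstar_{C_n}(\mb{Z}/2)^m$ are not flexibly HS-stable.
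\end{cor}

Some lower bound on the size of the vertex algebras is needed in Theorem \ref{main}, since $\bigstar_{C_4}\mb{Z}/2$ is virtually abelian and hence stable. Our value of $q$ is very large, and the argument says nothing about small vertex groups. In particular, it does not decide the case of the right-angled Coxeter group of the pentagon, which is raised in \cite{spaas}.

\begin{ques}
Given $n\geq5$, for which $m\geq2$ is $\bigstar_{C_n}\mb{Z}/m$ HS-stable?
\end{ques}

\end{document}
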